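\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\renewcommand{\a}{\alpha}
\newcommand{\mc}{\mathcal}

\begin{document}
\title{The exact size of superlevel sets for small caps on the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find, up to absolute constants, the largest measure of a superlevel set of a quadratic exponential sum with $N$ bounded coefficients on a square of side $R\in[N,N^2]$. The estimate of Fu, Guth and Maldague holds without its $N^\e$ loss once one term is multiplied by $\log(2+N/\a)$, where $\a$ is the height, and this factor is necessary. Consequently their conjecture on moments for $R=N^s$ is true for $1<s<2$ and false for $s=1$. We also obtain lossless small cap decoupling inequalities, and the lossless periodic $L^6$ Strichartz estimate on time intervals of length $1/\log N$.
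\end{abstract}

\maketitle

This paper removes the $N^\e$ loss from the superlevel set estimates of Fu, Guth and Maldague \cite{FGM} and identifies what takes its place. The results are easiest to state for exponential sums, so we start there. The versions for general functions are in \S\ref{results}.

Let $N\ge2$ be an integer, let $N\le R\le N^2$, and write $e(z)=e^{2\pi iz}$. Consider
\begin{equation}\label{sum}
F(x,t)=\sum_{\xi\in\Xi}a_\xi e(x\xi+t\xi^2),\qquad \Xi\subset[-1,1]\ \text{$\tfrac1N$-separated},\quad |a_\xi|\le1 .
\end{equation}
Put $U_\a=\{|F|\ge\a\}$, and let $Q_R$ denote a square of side $R$. Let $D(N,R,p)$ be the supremum of $N^{-p/2}R^{-2}\int_{Q_R}|F|^p$ over all such sums and squares. Requiring $|a_\xi|=1$ gives the same supremum, by convexity.

Demeter, Guth and Wang \cite{DGW} proved that $D(N,N^s,p)\le C_\e N^\e$ for $2\le p\le2+2s$, extending the case $s=2$ of Bourgain and Demeter \cite{BD}. In \cite{FGM} this was refined to a bound for $|U_\a\cap Q_R|$ which is sharp at every height up to a factor $N^\e$. That paper also conjectured that
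\begin{equation}\label{conj}
D(N,N^s,p)\le C(s)\qquad\text{for }1\le s<2,\quad 2\le p\le 2+2s .
\end{equation}
Johnsrude \cite{J}, building on Guth and Maldague \cite{GM}, reduced the loss in small cap decoupling to a power of $\log N$. Lossless estimates were recently found for $R=N^2$. Deng, Fan, Guo, Guo and Luo \cite{DFGGL} proved the weak $L^6$ bound on the torus, Li and Yung \cite{LY} independently obtained the sharp strong $L^6$ bound, and Du \cite{Du} proved the weak bound for canonical caps in $\R^2$. Our first theorem gives the exact order of magnitude for every $R$.

\begin{theorem}\label{exp}
For every sum \eqref{sum} and every $\a>0$,
\begin{equation}\label{expup}
|U_\a\cap Q_R|\lesssim\Big(\frac{N^2R^2}{\a^6}+\frac{N^2R}{\a^4}\log\Big(2+\frac N\a\Big)\Big)\sum_{\xi\in\Xi}|a_\xi|^2 .
\end{equation}
Moreover, there is an absolute $c>0$ such that for $0<\a\le cN$,
\begin{equation}\label{exact}
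\sup_{F,\,Q_R}\frac{|U_\a\cap Q_R|}{R^2}\sim\min\Big\{1,\ \frac N{\a^2},\ \frac{N^3}{\a^6}+\frac{N^3}{R\a^4}\log\Big(2+\frac N\a\Big)\Big\}.
\end{equation}
All implicit constants are absolute.
\end{theorem}

The logarithm comes from Besicovitch sets. Theorem \ref{exp} leads to the order of magnitude of every moment.

\begin{cor}\label{moments}
With constants depending only on $p$,
\[
D(N,R,p)\sim\begin{cases}
\big(1+\frac{N\log N}R\big)^{\frac p2-1}&\text{if }2\le p\le4,\\[2pt]
1+N^{\frac p2-1}/R&\text{if }4<p<\infty,\ p\ne6,\\[2pt]
\log N+N^2/R&\text{if }p=6 .
\end{cases}
\]
In particular, \eqref{conj} is true for $1<s<2$. For $s=1$ it is false for every $p\in(2,4]$.
\end{cor}

At $p=6$ we can allow arbitrary square summable coefficients.

\begin{theorem}\label{strich}
Let $S\subset\Z$ be finite with $\#S\ge2$, and let $0<\tau\le1$. For all complex $a_n$,
\[
\int_0^\tau\!\!\int_0^1\Big|\sum_{n\in S}a_ne(nx+n^2t)\Big|^6dx\,dt\lesssim(1+\tau\log\#S)\Big(\sum_{n\in S}|a_n|^2\Big)^3 .
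\]
\end{theorem}

The case $\tau=1$ is due to \cite{DFGGL,LY}. For $S=[-N,N]\cap\Z$ and $\tau=1/\log N$ there is no loss. This is the one-dimensional analogue of the estimate of Herr and Kwak \cite{HK}, and it was left open in \cite[\S1.1]{DFGGL}. Skouloudis and Yu \cite{SY} had proved it for $\tau=(\log N)^{-C}$ with a large constant $C$. The examples behind Corollary \ref{moments} show that both terms in $1+\tau\log\#S$ are needed.

\section{Main results}\label{results}

Let $N\ge1$ and $N\le R\le N^2$ be real numbers, and set
\[M=N^2/R.\]
Fix $C_0\ge1$. Call $f\in L^2(\R^2)$ \emph{admissible} if $\widehat f$ is supported in
\[\{(\xi,\eta):|\xi|\le C_0,\ |\eta-\xi^2|\le C_0/R\}.\]
Fix any $\xi_0\in\R$. The \emph{grid intervals} are $\xi_0+2^kN^{-1}[j,j+1)$, with $j\in\Z$ and integers $k\ge0$. Those of length $1/N$ are denoted by $\g$. For an interval $I$, let $f_I$ be the Fourier projection of $f$ to $I\times\R$. Thus $N\sim R^\beta$ gives the small caps of \cite{DGW,FGM}. We again write $U_\a=\{|f|\ge\a\}$.

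The notation $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. Constants may depend on $C_0$ and on the exponents $p,q,\beta$ where these occur, but on nothing else.

\begin{theorem}\label{uniform}
If $f$ is admissible and $\|f_\g\|_\infty\le1$ for all $\g$, then for all $\a>0$,
\[
|U_\a|\lesssim\Big(\frac{N^2}{\a^6}+\frac{N^2}{R\a^4}\log\Big(2+\frac N\a\Big)\Big)\|f\|_2^2 .
\]
\end{theorem}

This is the lossless form of \cite[Theorem 3]{FGM}. Together with the trivial bound $\a^{-2}\|f\|_2^2$, it is sharp by \eqref{exact}.

The next theorem takes account of which caps are present. Following \cite{FGM}, let $\lambda(s)$ be the largest number of $\g$ with $f_\g\ne0$ that meet one interval of length $s$, and put
\[\Gamma=\sup_{N^{-1}\le s\le R^{-1/2}}\lambda(s)\lambda(s^{-1}R^{-1}).\]
Since $\lambda(s)\le sN+2$, we have $\Gamma\lesssim M$.

\begin{theorem}\label{main}
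Let $f$ be admissible with $\|f_\g\|_\infty\le1$ for all $\g$, and suppose that at most $n$ of the $f_\g$ are nonzero. Put $L=\log(2+N/n)$. Then for all $\a>0$,
\[
|U_\a|\lesssim L^6\Big(\frac{n^2}{\a^6}+\frac\Gamma{\a^4}\log\Big(2+\frac n\a\Big)\Big)\|f\|_2^2 .
\]
\end{theorem}

Theorem \ref{uniform} is the case $n\sim N$. In \cite[Theorem 4]{FGM} the two logarithmic factors are replaced by $C_\e R^\e$.

\begin{cor}\label{dec}
Let $\frac12<\beta<1$, $N\sim R^\beta$ and $2\le p<\infty$. Suppose that $\frac3p+\frac1q<1$ or that $q=p$. Then every admissible $f$ satisfies
\[
\|f\|_p\lesssim\big(N^{\frac12-\frac1q}+N^{1-\frac1p-\frac1q}R^{-\frac1p}\big)\Big(\sum_\g\|f_\g\|_p^q\Big)^{1/q}.
\]
\end{cor}

For $q=p$ this is the small cap decoupling theorem of \cite{DGW} with no loss, including at the critical exponent $p=2+2/\beta$. Finally, Theorem \ref{strich} comes from the following estimate.

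\begin{theorem}\label{weighted}
If $f$ is admissible and at most $n$ of the $f_\g$ are nonzero, then
\[
\int_{\R^2}|f|^6\lesssim(M+\log2n)\Big(\sum_\g\|f_\g\|_\infty^2\Big)^2\|f\|_2^2 .
\]
\end{theorem}

For $M=1$ this follows from \cite{Du}, and its $p$-adic version is the main theorem of \cite{LY}. What is new is that $M$ and $\log 2n$ are added rather than multiplied.

We leave two questions open. We do not know whether the factor $L^6$ in Theorem \ref{main} can be removed; for $R=N^2$ it can, by \cite{Du}. We also do not prove Corollary \ref{dec} on the whole line $\frac3p+\frac1q=1$.

The proofs use the high/low method of Guth, Maldague and Wang \cite{GMW}, but no wave packets are pruned. Instead, the height $\a$ selects one square function, with so few terms that Cauchy--Schwarz forces it to be large on $U_\a$. A similar use of Cauchy--Schwarz appears in \cite{GM}. For Theorem \ref{main}, the new step is a truncated form of the C\'ordoba--Fefferman inequality \cite{C}, which replaces the broad/narrow argument. For Theorem \ref{weighted}, we divide the frequencies into intervals of equal mass, and handle their unequal lengths by a Calder\'on--Zygmund decomposition. Stopping times with a fixed threshold are also used in \cite{DFGGL,LY,Du}.

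The examples are in \S\ref{examples}. In \S\ref{implications} we deduce everything else from Theorems \ref{main} and \ref{weighted}. The tools are developed in \S\ref{tools}, and those two theorems are proved in \S\ref{pfmain} and \S\ref{pfweighted}.

\section{Sharp examples}\label{examples}

The first example below is a smoothed version of the major arc example of \cite{B,FGM}. The second uses Besicovitch compression, in the form given by Keich \cite{K}. That such compression obstructs endpoint restriction estimates was shown by Beckner, Carbery, Semmes and Soria \cite{BCSS}; see also \cite{A}.

\begin{prop}\label{lower}
Let $N$ be a large integer, $1\le K\le N$, and $\Lambda=\log(2N/K)$. For each of the quantities
\[
\text{\rm(a)}\ \ K^{-3},\qquad\qquad\text{\rm(b)}\ \ \min\Big\{\frac1K,\frac{N\Lambda}{RK^2}\Big\},
\]
there are a sum \eqref{sum} with $\Xi\subset N^{-1}\Z$ and a square $Q_R$ such that $|F|\gtrsim\sqrt{KN}$ on a proportion of $Q_R$ at least comparable to that quantity.
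\end{prop}

\begin{proof}[Proof of {\rm(a)}]
Fix a nonzero $\phi\in C_c^\infty(0,1)$ with $0\le\phi\le1$, and take $a_{n/N}=\phi(n/N)$. Let $q$ be odd, $0\le a,b<q$ and $(b,q)=1$. Put $\phi_{u,v}(y)=\phi(y)e(uy+vy^2)$. By Poisson summation,
\[
F\Big(\frac{Na}q+u,\frac{N^2b}q+v\Big)=\frac Nq\sum_{j\in\Z}\widehat{\phi_{u,v}}\Big(\frac{jN}q\Big)\sum_{k\bmod q}e\Big(\frac{(a+j)k+bk^2}q\Big).
\]
Each Gauss sum has modulus $\sqrt q$. If $|u|,|v|\le c$ and $q\le cN$ with $c$ small, then the term $j=0$ dominates, and $|F|\gtrsim N/\sqrt q$.

Use all odd $q\le Q:=\max(1,cN/K)$. The resulting squares of side $2c$ are disjoint modulo the period lattice $N\Z\times N^2\Z$, because distinct fractions $b/q$ are $Q^{-2}$-separated and $Q\le N$. Their number is $\sum_{q\le Q,\,q\text{ odd}}q\varphi(q)\gtrsim(N/K)^3$, where $\varphi$ is Euler's function. So $|F|\gtrsim\sqrt{KN}$ on a periodic set of density $\gtrsim K^{-3}$. Now average over translates of $Q_R$.
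\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Put $r=\min(R,N\Lambda/K)$ and $m=\lceil Kr/(2N)\rceil$. Then
\[
m\sim Kr/N,\qquad r/N\lesssim m,\qquad 2^m\le2e^{\Lambda/2}\lesssim\sqrt r .
\]
For $\epsilon\in\{0,1\}^m$ let $\xi_\epsilon=\sum_k\epsilon_k2^{-k}$ and $b_\epsilon=2r\sum_k\epsilon_k2^{-k}k/m$. Consider the triangles
\[
\Delta_\epsilon=\{(b_\epsilon-2\xi t,t):\xi_\epsilon\le\xi<\xi_\epsilon+2^{-m},\ 0\le t\le r\},
\]
each of area $2^{-m}r^2$.

Suppose that $(j-1)/m\le t/r\le j/m$. Once $\epsilon_1,\dots,\epsilon_{j-1}$ are fixed, the first coordinate ranges over an interval of length at most
\[
2r\Big(\sum_{k\ge j}2^{-k}\frac{k-j+1}m+2^{-m}\Big)=2r\Big(\frac{4\cdot2^{-j}}m+2^{-m}\Big).
\]
Multiplying by $2^{j-1}$ and integrating in $t$ gives $|\bigcup\Delta_\epsilon|\le6r^2/m$.

Project the triangles to the cylinder $(\R/N\Z)\times[0,r]$, and let $W$ be the sum of the indicator functions of the projections. The triangles have width at most $\omega=2^{1-m}r\lesssim N$, so $\int W\sim r^2$. If $|\xi_\epsilon-\xi_{\epsilon'}|=d>0$, the two projections meet for a set of $t$ of measure $\lesssim(1+dr/N)\omega/d$. So their intersection has area $\lesssim\omega^2(1/d+r/N)$. Summing over pairs gives $\int W^2\lesssim r^2(m+r/N)\lesssim mr^2$. By the bound on the union, the set $\{W\ge cm\}$ carries half of $\int W$ if $c$ is small. Cauchy--Schwarz then gives
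\[|\{W\ge cm\}|\gtrsim r^2/m\sim Nr/K.\]

Let $P$ be the least power of two with $P\ge\max(2^m,4\sqrt r)$. Then $P\sim\sqrt r$, and $P\le N$ because $r\le N\log 2N$. Divide $[0,1)$ into intervals $\theta$ of length $1/P$. For $\theta\subset[\xi_\epsilon,\xi_\epsilon+2^{-m})$ put
\[
F_\theta(x,t)=\sum_{y\in\theta\cap N^{-1}\Z}e\big(y(x-b_\epsilon)+y^2t\big).
\]
At the point $(b_\epsilon-2\xi t,t)$ with $\xi\in\theta$ and $0\le t\le r$, the phase is $(y-\xi)^2t-\xi^2t$. This varies by at most $1/16$ as $y$ runs over $\theta$, so $|F_\theta|\gtrsim N/P$ there. Hence $\sum_\theta|F_\theta|^2\gtrsim WN^2/r$, which is $\gtrsim KN$ on $\{W\ge cm\}$.

By the Paley--Zygmund inequality and Fubini's theorem, some choice of signs makes $|\sum\pm F_\theta|\gtrsim\sqrt{KN}$ on a fixed proportion of this set. The square $[0,R]^2$ contains $\gtrsim R/N$ periods in $x$. We obtain a set of measure $\gtrsim Rr/K$, as required.
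\end{proof}

Let $\Phi(\a)$ denote the right side of \eqref{exact}. Then $\Phi(\sqrt{KN})$ is bounded by a constant times the sum of (a) and (b), and $\Phi(2\a)\sim\Phi(\a)$. This proves the lower bound in \eqref{exact}: for $\a\le c\sqrt N$ use $K=1$, and for bounded $N$ use a single frequency.

\section{Implications of Theorems \ref{main} and \ref{weighted}}\label{implications}

Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]^2$ and $\widehat\psi$ supported in $B(0,\frac1{10})$. For a square $Q$ with center $z$ and side $r$, let $\psi_Q(x)=\psi((x-z)/r)$. If $F$ is an exponential sum as in \eqref{sum}, with arbitrary coefficients, then $f=\psi_{Q_R}F$ is admissible and
\begin{equation}\label{loc}
\|f\|_2^2\sim R^2\sum_\xi|a_\xi|^2,\qquad\|f_\g\|_\infty\le\|\widehat{f_\g}\|_1\lesssim\max_{\operatorname{dist}(\xi,\g)\le1/N}|a_\xi| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{exp}]
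Theorem \ref{uniform} and \eqref{loc} give \eqref{expup}. The first two terms in the minimum in \eqref{exact} are the trivial bound and Chebyshev's inequality. The lower bound was proved in \S\ref{examples}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moments}]
For $p>4$, multiply \eqref{expup} by $\a^p$ and sum over dyadic $\a$ with $\sqrt N\le\a\lesssim N$. The second term contributes $O(N^{p-1}R)$. The first contributes $O(N^{p/2}R^2)$ if $p<6$, $O(N^3R^2\log N)$ if $p=6$, and $O(N^{p-3}R^2)\le O(N^{p-1}R)$ if $p>6$.

For $p=4$, write $|f|^2=\sum f_\g\overline{f_{\g'}}$. The equal or adjacent pairs contribute a function with $L^\infty$ norm $O(N)$ and $L^1$ norm $O(\|f\|_2^2)$. Applying Lemma \ref{high} below to the other pairs gives $\|f\|_4^4\lesssim(N+M\log N)\|f\|_2^2$. H\"older's inequality between $L^2$ and $L^4$ covers $2\le p\le4$.

For the lower bounds we may assume that $N$ is large. Use Proposition \ref{lower}(a) with $K=1$, and (b) with $K=N$ and with $K=\max(1,N\log N/R)$. In (a) one function serves for all $K$. Summing over dyadic $K$, its sixth power has mean $\gtrsim N^3\log N$ over a period, and hence over some $Q_R$.
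\end{proof}

\begin{proof}[Proof of Theorem \ref{strich}]
Choose an integer $N\ge1/\tau$ with $S\subset[-N,N]$. Put $\Xi=S/N$ and $R=\tau N^2$, so that $M=1/\tau$. By Theorem \ref{weighted} and \eqref{loc},
\[R^{-2}\int_{[0,R]^2}|F|^6\lesssim(\tau^{-1}+\log\#S)\Big(\sum|a_n|^2\Big)^3.\]
By periodicity in $x$, the left side is comparable to $\tau^{-1}$ times the integral in the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dec}]
We may assume that $R$ is large. Let $p>4$ and $n\lesssim N$, and put
\[
B=L^6(n^{\frac p2-1}+Mn^{p-4}),\qquad\omega(z)=\min\Big(\frac z{\sqrt n},\frac{\sqrt n}z\Big)^\delta+\min\Big(\frac zn,\frac nz\Big)^\delta,
\]
with $\delta=\delta(p,\beta)>0$ small. Under the hypotheses of Theorem \ref{main},
\begin{equation}\label{decay}
\a^p|U_\a|\lesssim B\,\omega(\a)\|f\|_2^2 .
\end{equation}
For $\a\le\sqrt n$ this is Chebyshev's inequality, and for $\a>n$ the set is empty. In between it follows from Theorem \ref{main}. When $p\ge6$, we use here that $1\lesssim M(\a/n)^\delta$, which holds because $M\sim N^{2-1/\beta}$.

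Choose $\phi_\g$ with $\|\phi_\g\|_1\lesssim1$ such that $\phi_\g*f_\g=f_\g$ and $\widehat{\phi_\g}$ is supported where $\xi\in3\g$ and $|\eta-\xi^2|\lesssim1/R$. We may restrict to every third $\g$, so that the intervals $3\g$ belong to a grid. We claim that for any functions $F_\g\in L^2\cap L^p$, at most $n$ of them nonzero,
\begin{equation}\label{lplp}
\Big\|\sum_\g\phi_\g*F_\g\Big\|_p^p\lesssim B\sum_\g\|F_\g\|_p^p .
\end{equation}
For $h\in2^\Z$ let $F_\g^h=F_\g1_{h<|F_\g|\le2h}$, $f^h=\sum_\g\phi_\g*F^h_\g$ and $\nu_h=\sum_\g\|F_\g^h\|_p^p$. By \eqref{decay} for the new grid,
\[\a^p|\{|f^h|\ge\a\}|\lesssim B\,\omega(\a/h)\nu_h.\]
Given $\a$, put $c_h=c\,\omega(\a/h)^{1/(2p+2\delta)}$, with $c$ so small that $\sum_hc_h<1$. Since $\omega(c_hz)\le c_h^{-\delta}\omega(z)$,
\[
\a^p\Big|\Big\{\Big|\sum_hf^h\Big|\ge\a\Big\}\Big|\le\a^p\sum_h|\{|f^h|\ge c_h\a\}|\lesssim B\sum_h\omega(\a/h)^{1/2}\nu_h .
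\]
Summing over dyadic $\a$ proves \eqref{lplp}.

Now suppose also that $\frac3p+\frac1q<1$, and normalize $\sum\|f_\g\|_p^q=1$. Order the $\g$ by decreasing $\|f_\g\|_p$. For $n=1,2,4,\dots$, those with rank in $[n,2n)$ have $\|f_\g\|_p\le n^{-1/q}$. By \eqref{lplp}, their sum has $L^p$ norm
\[\lesssim\log(2+N/n)^{6/p}\big(n^{\frac12-\frac1q}+M^{\frac1p}n^{1-\frac3p-\frac1q}\big).\]
If $p\le6$, both exponents of $n$ are positive. If $p>6$, the second term dominates the first. Summing over $n$ proves the corollary for $p>4$.

For $q=p\le4$, interpolate \eqref{lplp} at $p=2+2/\beta$ and $n\sim N$ with the $L^2$ bound. If $p\le4$ and $\frac3p+\frac1q<1$, then $q>p$, and we apply H\"older's inequality to the case $q=p$.
\end{proof}

\section{Tools}\label{tools}

Throughout this section $f$ is admissible.

\subsection{A high lemma}
Let $d(\g,\g')$ be $N$ times the distance between the centers of $\g$ and $\g'$. The following is a variant of the first high lemma of \cite{FGM}.

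\begin{lemma}\label{high}
Let $\mc A$ be a set of ordered pairs with $d=d(\g,\g')\ge2$, and let the $w_{\g\g'}$ be probability measures. Then
\[
\Big\|\sum_{(\g,\g')\in\mc A}(f_\g\overline{f_{\g'}})*w_{\g\g'}\Big\|_2^2\lesssim\sum_{(\g,\g')\in\mc A}\lambda\Big(\frac N{Rd}\Big)\|f_\g f_{\g'}\|_2^2,
\]
and $\lambda(N/(Rd))\lesssim1+M/d$.
\end{lemma}

\begin{proof}
A point $\zeta$ in the Fourier support of $f_\g\overline{f_{\g'}}$ satisfies
\[\zeta_1=\xi-\xi',\qquad\zeta_2=(\xi+\xi')\zeta_1+O(1/R)\]
for some $\xi\in\overline\g$ and $\xi'\in\overline{\g'}$. Hence $d\sim N|\zeta_1|$, and $\zeta$ determines $\xi$ up to $O(N/(Rd))$. Given $\zeta$ and $\g$, there are $O(1)$ choices of $\g'$. So $\zeta$ lies in the supports of $O(\lambda(N/(Rd)))$ nonzero terms. Apply Cauchy--Schwarz and Plancherel. The last assertion follows from $\lambda(s)\le sN+2$.
\end{proof}

\subsection{A truncated square function estimate}
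Fix a grid length $\sigma$ with $R^{-1/2}\le\sigma\lesssim1$, and let $\theta$ denote the grid intervals of length $\sigma$. Write $c_I$ for the center of an interval $I$, and define
\[
\|y\|_\theta=\sigma|y_1+2c_\theta y_2|+\sigma^2|y_2|,\qquad w_\theta(y)=c\,\sigma^3(1+\|y\|_\theta)^{-3},
\]
with $c$ chosen so that $\int w_\theta=1$. Put $G_\theta=|f_\theta|^2*w_\theta$ and $G=\sum_\theta G_\theta$. The Fourier support of $f_\theta$ lies in an $O(\sigma)\times O(\sigma^2)$ parallelogram dual to $\|\cdot\|_\theta$. Therefore
\begin{equation}\label{slow}
|f_\theta|^2\lesssim G_\theta,\qquad G_\theta(x+y)\le(1+\|y\|_\theta)^3G_\theta(x).
\end{equation}

\begin{prop}\label{trunc}
Suppose that at most $K$ of the $f_\theta$ are nonzero, where $K\ge1$. Then there is a constant $C$ such that for every $\rho>0$,
\[
\int\big(|f|^2-CK\rho\big)_+^2\lesssim\int_{\{G>\rho\}}G^2 .
\]
\end{prop}

\begin{proof}
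For a union $X$ of intervals $\theta$, let $G_X=\sum_{\theta\subset X}G_\theta$, and let $K_X$ count the $\theta\subset X$ with $f_\theta\ne0$.

We use a Whitney decomposition, as in \cite{TVV}. Write $I\sim J$ if $I$ and $J$ are grid intervals of the same length $s\ge\sigma$ which are neither equal nor adjacent, but whose parents are adjacent. The squares $I\times J$ are disjoint, and
\begin{equation}\label{whit}
|f|^2=\sum_{I\sim J}f_I\overline{f_J}+O(G),
\end{equation}
where the error comes from equal or adjacent $\theta,\theta'$.

Fix $I\sim J$, and let $V=V_{IJ}$ be the smallest interval containing both. Put $\|y\|=\sigma|y_1+2c_Iy_2|+\sigma s|y_2|$. Then $\|y\|_\theta\lesssim\|y\|$ for $\theta\subset V$, so by \eqref{slow}
\begin{equation}\label{slow2}
G_X(x+y)\lesssim(1+\|y\|)^3G_X(x)\qquad\text{for }X=I,J,V .
\end{equation}
The Fourier support of $f_I\overline{f_J}$ lies where $s\le|\zeta_1|\le4s$ and $|\zeta_2-2c_I\zeta_1|\lesssim s^2$. Let $\widehat{k_{IJ}}$ be a smooth bump adapted to this region, equal to $1$ on it, and supported where $|\zeta_1|\sim s$ and $|\zeta_2-2c_I\zeta_1|\lesssim s^2$. A point $\zeta$ of its support determines $s$ up to a constant factor and $c_I$ up to $O(s)$. So these supports have bounded overlap as the pair varies over all scales. The kernel decays rapidly in $(s/\sigma)\|y\|$, and hence
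\begin{equation}\label{ker}
\int|k_{IJ}(y)|(1+\|y\|)^9\,dy\lesssim1 .
\end{equation}
Let $\Omega=\{G_V>C_1\rho\}$, with $C_1$ large. Split $f_I\overline{f_J}=H_{IJ}+B_{IJ}$, where
\[
H_{IJ}=k_{IJ}*(1_\Omega f_I\overline{f_J}),\qquad B_{IJ}=k_{IJ}*(1_{\Omega^c}f_I\overline{f_J}).
\]

\smallskip\noindent\underline{The terms $H_{IJ}$.}
Tile the plane by translates $T$ of the parallelogram $\{\sigma|y_1+2c_Iy_2|\le1,\ \sigma s|y_2|\le1\}$, and let $\psi_T$ be the corresponding affine image of $\psi$. For $\theta\subset I$ and $\theta'\subset J$, put $a=c_\theta-c_I$ and $b=c_{\theta'}-c_I$. On the Fourier support of $\psi_Tf_\theta\overline{f_{\theta'}}$,
\[\zeta_1=a-b+O(\sigma),\qquad\zeta_2-2c_I\zeta_1=(a-b)(a+b)+O(\sigma s).\]
Since $|a-b|\sim s$ and $|a+b|\lesssim s$, the point $\zeta$ determines $a$ and $b$ up to $O(\sigma)$. By Plancherel, \eqref{slow} and \eqref{slow2},
\[
\int_T|f_If_J|^2\lesssim\int|\psi_T|^2G_IG_J\lesssim\int_TG_IG_J .
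\]
If $T$ meets $\Omega$ and $C_1$ is large, then $G\ge G_V>\rho$ on $T$, by \eqref{slow2}. Thus
\begin{equation}\label{H}
\Big\|\sum_{I\sim J}H_{IJ}\Big\|_2^2\lesssim\sum_{I\sim J}\int_{\{G>\rho\}}G_IG_J\le\int_{\{G>\rho\}}G^2 .
\end{equation}

\smallskip\noindent\underline{The terms $B_{IJ}$.}
Fix $x$. By Cauchy--Schwarz, $|f_If_J|\lesssim(K_IK_JG_IG_J)^{1/2}$. If $x-y\notin\Omega$, then $G_V(x)\lesssim(1+\|y\|)^3\rho$. So \eqref{slow2} and \eqref{ker} give
\begin{equation}\label{B}
|B_{IJ}|\lesssim(K_IK_JG_IG_J)^{1/2}\min(1,\rho/G_V)^2,
\end{equation}
where from now on all functions are evaluated at $x$. We claim that for every $t>0$,
\begin{equation}\label{pack}
\sum_{I\sim J:\ G_V\le t}(K_IK_JG_IG_J)^{1/2}\le6Kt .
\end{equation}
Order the $\theta$ from left to right. For $i\in\Z$, let $A_i$ be the union of those $\theta$ for which
\[G_\theta\le t\qquad\text{and}\qquad it\le\sum_{\theta'<\theta}G_{\theta'}<(i+2)t.\]
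Then $G_{A_i}\le3t$, and each $\theta$ lies in at most two of the $A_i$. Every interval $V$ with $G_V\le t$ is contained in some $A_i$. Since the squares $I\times J$ are disjoint, Cauchy--Schwarz bounds the sum over pairs with $V\subset A_i$ by $K_{A_i}G_{A_i}$. Summing over $i$ proves \eqref{pack}.

Using \eqref{pack} with $t=2^j\rho$ for $j\ge0$, we get from \eqref{B}
\[\sum_{I\sim J}|B_{IJ}|\lesssim\sum_{j\ge0}4^{-j}K2^j\rho\lesssim K\rho.\]
Finally, $G\le\rho+G1_{\{G>\rho\}}$. The proposition now follows from \eqref{whit} and \eqref{H}.
\end{proof}

\subsection{Bilinear restriction}
We record the classical estimate in the form we need.

\begin{lemma}\label{bil}
Let $r\ge1$. Suppose that $\widehat u$ and $\widehat v$ are supported in the set $\{|\xi|\lesssim1,\ |\eta-\xi^2|\lesssim1/r\}$, over two intervals at distance $\gtrsim1$. Then $\|uv\|_2^2\lesssim r^{-2}\|u\|_2^2\|v\|_2^2$.
\end{lemma}

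\begin{proof}
Fix $\zeta$. If $(\xi,\eta)\in\operatorname{supp}\widehat u$ and $\zeta-(\xi,\eta)\in\operatorname{supp}\widehat v$, then $\xi^2+(\zeta_1-\xi)^2=\zeta_2+O(1/r)$. On the interval of possible $\xi$, the derivative of the left side has size $\gtrsim1$. So these $(\xi,\eta)$ form a set of area $O(r^{-2})$. Apply Cauchy--Schwarz to $\widehat u*\widehat v(\zeta)$ and integrate in $\zeta$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Let $A$ be a large constant. If $\a^2\le AL^2n$, the theorem follows from Chebyshev's inequality, and if $\a>n$, the set $U_\a$ is empty. So assume that $AL^2n<\a^2\le n^2$, and put
\[K=\frac{\a^2}{AL^2n}\ge1,\qquad m=\frac nK=\frac{AL^2n^2}{\a^2}.\]
Call $\g$ \emph{occupied} if $f_\g\ne0$.

\smallskip\noindent\underline{Choosing the scale.}
Let $\sigma_1$ be the least grid length which is at least $\max(1/K,R^{-1/2})$. Start with the grid intervals of length $\sigma_1$. Bisect an interval whenever it contains more than $m$ occupied $\g$ and has length at least $2R^{-1/2}$, and repeat until this stops. The final intervals have length at least $R^{-1/2}$, and they have three further properties.
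\begin{enumerate}
\item They have $O(L)$ different lengths. Indeed, if any bisection occurs, then $\sigma_1<2/K$ and all lengths are at least $m/(2N)=n/(2KN)$.
\item For each length, $O(1/\sigma_1)$ of them contain an occupied $\g$. This is clear for length $\sigma_1$. For a smaller length there are at most $2n/m=2K$ intervals.
\item Each contains at most $m+\lambda(2R^{-1/2})\lesssim m+\Gamma$ occupied $\g$.
\end{enumerate}
When $n\sim N$, as in Theorem \ref{uniform}, there are only $O(1)$ lengths.

Let $f^\sigma$ be the sum of the $f_\theta$ over the final intervals $\theta$ of length $\sigma$. By (1), $U_\a$ is covered by the sets $\{|f^\sigma|\ge c\a/L\}$. Fix $\sigma$. By (2), we may apply Proposition \ref{trunc} to $f^\sigma$ with $O(1/\sigma_1)$ in place of $K$ and with $\rho=c'\a^2\sigma_1/L^2$, where $c'>0$ is small and independent of $A$. This gives
\begin{equation}\label{step}
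(\a/L)^4\,|\{|f^\sigma|\ge c\a/L\}|\lesssim\int_{\{G>\rho\}}G^2,
\end{equation}
where
\[G=\sum_\theta\sum_{\g,\g'\subset\theta}(f_\g\overline{f_{\g'}})*w_\theta\]
and $\theta$ runs over the final intervals of length $\sigma$.

\smallskip\noindent\underline{The low part.}
Put $d_0=\rho/(6n)$. Since $\rho\ge c'An$, we have $d_0\ge1$ if $A$ is large. The pairs with $d(\g,\g')\le d_0$ contribute at most $(2d_0+1)n\le\rho/2$ to $G$. Let $h$ be the contribution of the other pairs. Then $G\le2|h|$ on $\{G>\rho\}$.

\smallskip\noindent\underline{The high part.}
By Lemma \ref{high},
\[
\|h\|_2^2\lesssim\sum_\theta\sum_{\g\subset\theta}\|f_\g\|_2^2\sum_{\substack{\g'\subset\theta\text{ occupied}\\ d=d(\g,\g')>d_0}}\lambda\Big(\frac N{Rd}\Big).
\]
In the inner sum, each term with $d\ge M$ is $O(1)$. By (3), these terms contribute $O(m+\Gamma)$. For dyadic $D\le M$, the terms with $D\le d<2D$ contribute
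\[\lesssim\lambda(D/N)\,\lambda(N/(RD))\le\Gamma.\]
Here we used that $s\mapsto s^{-1}R^{-1}$ exchanges $[N^{-1},R^{-1/2}]$ and $[R^{-1/2},N/R]$. Since $d_0<d\le\sigma_1N$, the number of relevant $D$ is
\[
\lesssim\log\Big(2+\frac{\sigma_1N}{d_0}\Big)\lesssim\log\Big(2+\frac{L^2nN}{\a^2}\Big)\lesssim L\log\Big(2+\frac n\a\Big).
\]
Therefore
\[
\int_{\{G>\rho\}}G^2\lesssim\Big(\frac{L^2n^2}{\a^2}+L\,\Gamma\log\Big(2+\frac n\a\Big)\Big)\|f^\sigma\|_2^2 .
\]
Insert this in \eqref{step} and sum over $\sigma$, using $\sum_\sigma\|f^\sigma\|_2^2=\|f\|_2^2$. This proves Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{weighted}}\label{pfweighted}

\subsection{The broad estimate}

\begin{prop}\label{broad}
Let $I,J$ be distinct, non-adjacent grid intervals of length $s$, contained in an interval of length $4s$. Let $u=u_I$ and $v=v_J$ be admissible, each with at most $n$ nonzero pieces, and suppose that $\sum_\g\|u_\g\|_\infty^2=\sum_\g\|v_\g\|_\infty^2=1$. Then
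\[
\int\min(|u|,|v|)^6\lesssim(M+\log2n)\big(\|u\|_2^2+\|v\|_2^2\big).
\]
\end{prop}

\begin{proof}
Suppose first that $sN\le M$. Cauchy--Schwarz gives $\|uv\|_\infty\le sN$, and Lemma \ref{high} gives $\|uv\|_2^2\lesssim\frac M{sN}\|u\|_2^2$. Hence $\int|uv|^3\lesssim M\|u\|_2^2$, which suffices.

Now let $sN>M$. Parabolic rescaling replaces $(N,R)$ by $(sN,s^2R)$. It preserves $M$, and it multiplies both sides of the inequality by the same factor. Also $s^2R>sN$. So we may assume that $s=1$, that $I,J\subset[-4,4]$, and still that $N\le R\le N^2$. Put $f=u+v$ and $b_\g=\|f_\g\|_\infty^2$. The \emph{mass} of a union of intervals $\g$ is the sum of the corresponding $b_\g$.

For $K=1,2,4,\dots$, partition $I$ and $J$ into $O(K)$ intervals $\pi$, each of which is a single $\g$ or a union of $\g$ of mass at most $1/K$. To do this, isolate those $\g$ at which the cumulative mass reaches or passes a new multiple of $1/K$, and take also the intervals between them. Put
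\[
g=\sum_\pi|f_\pi|^2,\qquad h_K=\sum_\pi\sum_{\substack{\g,\g'\subset\pi\\ d(\g,\g')\ge2}}f_\g\overline{f_{\g'}} .
\]
Then $g\le6+|h_K|$. We will prove that, for a large constant $A$,
\begin{align}
K^2\,|\{\min(|u|,|v|)>A\sqrt K\}|&\lesssim\|h_K\|_2^2,\label{cz}\\
\sum_{K\le n}K\|h_K\|_2^2&\lesssim(M+\log2n)\|f\|_2^2.\label{sumK}
\end{align}
These imply the proposition. Indeed $|u|\le\sqrt n$, and the region where the minimum is at most $A$ contributes $O(\|u\|_2^2)$.

\smallskip\noindent\underline{Proof of \eqref{cz}.}
For a square $Q$ with center $z$ and side $r$, put
\[w_Q(x)=(1+|x-z|/r)^{-3},\qquad g(Q)=r^{-2}\int g\,w_Q.\]
Tile the plane by squares of side $R$. For such a square $Q'$, the functions $\psi_{Q'}f_\g$ have boundedly overlapping Fourier supports, because $R\ge N$. Hence $\int_{Q'}g\lesssim R^2\sum b_\g\lesssim R^2$. It follows that $g(Q)\lesssim1$ for every square $Q$ of side $R$.

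Subdivide these squares dyadically, and select the maximal squares with $g(Q)>A_0$, where $A_0$ is a large constant. A selected square has a parent with $g(\cdot)\le A_0$, so it satisfies $g(Q)\lesssim1$. Let $\mc M$ be the Hardy--Littlewood maximal operator. For every square, $g(Q)\lesssim1+\inf_Q\mc Mh_K$. So if $A_0$ is large, then $\mc Mh_K>1$ on each selected square, and
\begin{equation}\label{area}
\sum_{Q\text{ selected}}|Q|\lesssim\|h_K\|_2^2 .
\end{equation}
Outside the selected squares, $g\lesssim1$ by continuity. There $|u|\lesssim\sqrt K$ by Cauchy--Schwarz, so for large $A$ the set in \eqref{cz} is covered by the selected squares.

Fix a selected square $Q$ of side $r$. Call $\pi$ \emph{short} if $|\pi|\le1/r$, and \emph{long} otherwise. If $\pi$ is short, then $\widehat{f_\pi}$ is supported in a disc of radius $O(1/r)$, so $|f_\pi|^2\lesssim r^{-2}\int|f_\pi|^2w_Q$ on $Q$. Consequently
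\[\sum_{\pi\text{ short}}|f_\pi|\lesssim\sqrt{Kg(Q)}\lesssim\sqrt K\qquad\text{on }Q.\]
Let $u'$ and $v'$ be the sums of the $f_\pi$ over the long intervals in $I$ and in $J$. If $A$ is large, then $|u'v'|\ge K$ on the part of $Q$ which lies in the set in \eqref{cz}. If there are no long intervals, this part is empty.

Otherwise $1<r\le R$. For long $\pi$ the functions $\psi_Qf_\pi$ have boundedly overlapping Fourier supports, so
\[\|\psi_Qu'\|_2^2+\|\psi_Qv'\|_2^2\lesssim r^2g(Q)\lesssim r^2.\]
Lemma \ref{bil}, applied to $\psi_Qu'$ and $\psi_Qv'$, gives $\int_Q|u'v'|^2\lesssim|Q|$. Together with \eqref{area}, this proves \eqref{cz}.

\smallskip\noindent\underline{Proof of \eqref{sumK}.}
Apply Lemma \ref{high}, and in each pair take the $L^\infty$ norm of the factor with the smaller mass. This gives
\[
\|h_K\|_2^2\lesssim\sum_\pi\sum_{\g\subset\pi}\|f_\g\|_2^2\sum_{\substack{\g'\subset\pi,\ \g'\ne\g\\ b_{\g'}\le b_\g}}\Big(1+\frac M{d(\g,\g')}\Big)b_{\g'} .
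\]
The inner sum is empty unless $\pi$ has mass at most $1/K$. So the term $1$ contributes $O(K^{-1}\|f\|_2^2)$, and in total $O(\log(2n)\|f\|_2^2)$ to \eqref{sumK}.

For the other term, fix $\g$ with $b_\g>0$. By symmetry it suffices to consider the intervals $\g_1,\g_2,\dots$ to its right, where $d(\g,\g_k)=k$. Put $b'_k=b_{\g_k}$ if $b_{\g_k}\le b_\g$, and $b_k'=0$ otherwise. Let $S_k=b_\g+b_1'+\dots+b'_k$. If $\g$ and $\g_k$ lie in the same $\pi$, then $K\le1/S_k$. The sum of such dyadic $K$ is at most $2/S_k$. Since $S_k\le2kb_\g$,
\[
\sum_{k\ge1}\frac{b'_k}{kS_k}\le2b_\g\sum_{k\ge1}\frac{S_k-S_{k-1}}{S_k^2}\le\frac{2b_\g}{S_0}=2 .
\]
So this term contributes $O(M\|f\|_2^2)$, which proves \eqref{sumK}.
\end{proof}

\subsection{Bilinear reduction}
The argument here is a real-variable version of the orthogonal expansion of $f^3$ used by Li and Yung \cite{LY} over $\mathbb Q_p$.

Fix $N$, $R$, $n$ and the grid. Let $\mc K$ be the best constant in $\|f\|_6^6\le\mc K\mu^2\|f\|_2^2$ for admissible $f$ with at most $n$ nonzero pieces, where $\mu=\sum_\g\|f_\g\|_\infty^2$. Cauchy--Schwarz gives $\mc K\le n^2<\infty$. Write $\mu(I)=\sum_{\g\subset I}\|f_\g\|_\infty^2$.

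Let $s_0$ be the least grid length which is at least $CR^{-1/2}$, with $C$ large. Call a triple of grid intervals of equal length \emph{close} if they are pairwise equal or adjacent. Call it a \emph{Whitney triple} if its length is at least $s_0$ and it is not close, but the triple of parents is close. The cubes $I_1\times I_2\times I_3$ given by the Whitney triples and by the close triples of length $s_0$ partition the frequencies. So $f^3$ is the sum of the corresponding products $f_{I_1}f_{I_2}f_{I_3}$.

On the Fourier support of a Whitney product of length $s$,
\[
\zeta_1=\xi_1+\xi_2+\xi_3,\qquad3\zeta_2-\zeta_1^2=\sum_{i<j}(\xi_i-\xi_j)^2+O(1/R)\sim s^2 ,
\]
with $\xi_i\in\overline{I_i}$. Thus $\zeta$ determines $s$ up to a constant factor, and then $\zeta_1$ determines the triple up to $O(1)$ choices. The close triples of length $s_0$ are also determined by $\zeta_1$ up to $O(1)$ choices. By Plancherel,
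\begin{equation}\label{cube}
\|f\|_6^6\lesssim\sum_{\text{Whitney}}\int|f_{I_1}f_{I_2}f_{I_3}|^2+\sum_{|I|=s_0}\int|f_I|^6 .
\end{equation}
For $|I|=s_0$ we have $\|f_I\|_\infty^4\le(s_0N)^2\mu^2\lesssim M\mu^2$. So the last sum is $O(M\mu^2\|f\|_2^2)$.

Consider a Whitney triple with all $\mu(I_i)>0$, labelled so that $I_1$ and $I_2$ are distinct and non-adjacent. Put $u_i=\mu(I_i)^{-1/2}f_{I_i}$. For any $\e>0$,
\[
|u_1u_2u_3|^2\le\min(|u_1|,|u_2|)^2\max_i|u_i|^4\le\e\max_i|u_i|^6+\e^{-2}\min(|u_1|,|u_2|)^6 .
\]
By the definition of $\mc K$ and Proposition \ref{broad},
\[
\int|f_{I_1}f_{I_2}f_{I_3}|^2\lesssim\big(\e\mc K+\e^{-2}(M+\log2n)\big)\sum_{i=1}^3\|f_{I_i}\|_2^2\prod_{j\ne i}\mu(I_j).
\]
The cubes are disjoint, and both $\mu(I)$ and $\|f_I\|_2^2$ are additive in $I$. Hence the sum on the right, added over all Whitney triples, is at most $3\mu^2\|f\|_2^2$. Now \eqref{cube} gives
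\[\mc K\lesssim\e\mc K+\e^{-2}(M+\log2n)+M.\]
Taking $\e$ to be a small constant proves Theorem \ref{weighted}.\qed

\end{document}
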